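\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\sq}[1]{#1\otimes #1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}

\title[Three incompatible wells]{Three incompatible wells admitting nowhere $C^1$ Lipschitz deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Three-well problem, incompatible wells, convex integration, $T_3$-configurations, self-accommodation, nowhere $C^1$ Lipschitz solutions}

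\begin{document}

\begin{abstract}
We consider Lipschitz maps whose gradients lie in three wells $SO(3)U_i$ of equal determinant. For wells without rank-one connections, nontrivial approximate solutions have been known since 1994, whereas the linearized form of the basic example was recently shown to have only affine exact solutions. We prove that the nonlinear problem is not rigid. Whenever the three numbers $\det(U_i^2-U_{i+1}^2)$ are all positive or all negative, there are exact solutions that are nowhere $C^1$, for a relatively open set of affine boundary values. Under the same sign condition the linearized inclusion is always rigid. As an application, every volume-preserving martensitic transformation of a cubic crystal admits stress-free deformations equal to the identity on the boundary of any bounded domain. The proof adapts to frame-indifferent wells the families of $T_N$-configurations that Liao and Yan used for equations in divergence form.
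\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the differential inclusion
\begin{equation}\label{DI}
Du(x)\in K=\bigcup_{i=1}^N SO(3)U_i\quad\text{for a.e. }x\in\Omega,
\end{equation}
where $\Omega\subset\R^3$ is a bounded domain, $u\colon\Omega\to\R^3$ is Lipschitz, and $U_1,\dots,U_N$ are distinct symmetric positive definite matrices. In the theory of Ball and James \cite{BJ87,BJ92}, the \emph{wells} $SO(3)U_i$ represent variants of martensite, and the solutions of \eqref{DI} are the stress-free deformations. Variants related by symmetry have equal determinants. We assume this throughout and, after a dilation, write
\[
C_i=U_i^2,\qquad \det C_i=1 .
\]

Two wells are \emph{compatible} if they contain matrices whose difference has rank one. With our normalization, this happens exactly when $\det(C_i-C_j)=0$; see \cite{BJ87}. A compatible pair produces simple laminates. We call $K$ \emph{rigid} if every solution of \eqref{DI} is affine. The basic question is for which $N$ pairwise incompatibility forces rigidity.

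A single well is rigid by the Liouville--Reshetnyak theorem \cite{Re67}. In the plane, any finite number of pairwise incompatible wells is rigid; see \cite{Sv93} and \cite[Example 8]{BJ15}. For two incompatible wells in three dimensions, rigidity was proved under an algebraic condition in \cite{Ma92}, and for all relative stretches in a large neighbourhood of the identity in \cite{DKMS00}. The latter paper also shows that the rank-one convex hull of two incompatible wells is always trivial. If wells are replaced by single matrices, the answer is known: four matrices without rank-one connections are rigid \cite{CK02}, and five need not be, by an example of Kirchheim and Preiss \cite{Ki03}; see also \cite{FS18}.

For three wells, Bhattacharya, Firoozye, James and Kohn \cite{BFJK94} found that pairwise incompatibility does not exclude nontrivial \emph{approximate} solutions. Their example comes from a $T_3$-configuration of three diagonal strains in linearized elasticity. Chenchiah and Schl\"omerkemper \cite{CS13} described such configurations by a sign condition on determinants and found non-diagonal ones in monoclinic martensite. More recently, Indergand, Kochmann, R\"uland, Tribuzio and Zillinger \cite{IKRTZ24} proved that the linearized inclusion of \cite{BFJK94} has only affine \emph{exact} solutions, and they noted that their result does not cover the non-diagonal configurations. To our knowledge, it has remained open whether three, or even four, pairwise incompatible wells must be rigid in the nonlinear theory.

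We show that they need not be. In fact, rigidity fails for every triple satisfying the sign condition, whatever the size of the strains. For three wells, indices are read modulo $3$, and we put
\[
\delta_i=\det(C_i-C_{i+1}),\qquad i=1,2,3.
\]

\begin{theorem}\label{main}
Let $N=3$, and assume one of the following:
\begin{itemize}
\item[(A)] $\delta_1,\delta_2,\delta_3$ are all positive or all negative;
\item[(B)] $\delta_1=\delta_2=\delta_3=0$, and some linear combination of $C_1-C_2$ and $C_2-C_3$ is invertible.
\end{itemize}
Then there is a relatively open set $\mathcal O\subset SL(3)$, with $K\subset\overline{\mathcal O}$, having the following property. For every bounded domain $\Omega\subset\R^3$, every $F\in\mathcal O$ and every $\epsilon>0$, the problem
\begin{equation}\label{DP}
\begin{cases}
Du\in K&\text{a.e. in }\Omega,\\
u(x)=Fx&\text{on }\partial\Omega
\end{cases}
\end{equation}
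has a Lipschitz solution which is nowhere $C^1$ in $\Omega$ and satisfies $\sup_\Omega|u(x)-Fx|<\epsilon$. More precisely, in every ball contained in $\Omega$, at least two wells are used on sets of positive measure.
\end{theorem}

In case (A) the wells are pairwise incompatible. In case (B) they are pairwise compatible. That case contains the three tetragonal wells, for which Lipschitz solutions of \eqref{DP} were constructed by Conti, Dolzmann and Kirchheim \cite{CDK07}, building on \cite{DK03}.

The two cases together give an attainment theorem for all cubic crystals. Let $\mathcal G_0\subset SO(3)$ be the tetrahedral group, generated by the cyclic permutation of the coordinate axes and the half-turns about them. It is contained in the rotation group of the cube.

\begin{theorem}\label{cubic}
Let $\mathcal G\subset SO(3)$ be a finite group containing $\mathcal G_0$. Let $U\neq I$ be symmetric and positive definite with $\det U=1$, and let
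\begin{equation}\label{variants}
K=\bigcup_{R\in\mathcal G}SO(3)R^TUR .
\end{equation}
Then, for all $F\in SL(3)$ in a neighbourhood of $I$ and every bounded domain $\Omega$, problem \eqref{DP} has infinitely many Lipschitz solutions that are nowhere $C^1$.
\end{theorem}

For $F=I$, the condition $\det U=1$ is also necessary, because the determinant is a null Lagrangian. Bhattacharya \cite{Bh92} showed that, for cubic crystals, this condition characterizes self-accommodation in the sense of minimizing sequences. Theorem \ref{cubic} shows that exact minimizers exist as well. It extends the tetragonal result of \cite{CDK07} to the trigonal, orthorhombic, monoclinic and triclinic transformations, and it answers the attainment question of \cite{Ba02} for these boundary values. With $\mathcal G=\mathcal G_0$ and $U=\diag(a,b,c)$, where $a,b,c$ are distinct and $abc=1$, the set $K$ consists of three pairwise incompatible wells. This is the nonlinear form of the example in \cite{BFJK94,IKRTZ24}.

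Without boundary conditions, no assumption on the group is needed.

\begin{corollary}\label{sym}
Let $\mathcal G\subset SO(3)$ be any finite group. If the set \eqref{variants} contains more than one well, then it is not rigid.
\end{corollary}

The linearized theory behaves in the opposite way. The next result extends \cite[Theorem 1]{IKRTZ24} to all triples satisfying the sign condition, including the non-diagonal ones.

\begin{theorem}\label{linear}
Let $E_1,E_2,E_3$ be symmetric $3\times3$ matrices such that the numbers $\det(E_i-E_{i+1})$ are all positive or all negative. If $v\in W^{1,1}_{\mathrm{loc}}(\Omega;\R^3)$ and $\frac12(Dv+Dv^T)\in\{E_1,E_2,E_3\}$ a.e. in a domain $\Omega$, then $v$ is affine.
\end{theorem}

\begin{remark}
\leavevmode

(i) If the $E_i$ in Theorem \ref{linear} are trace-free, then $U_i=\exp(sE_i)$ satisfies (A) for all small $s>0$. Thus linearization gives the wrong answer at arbitrarily small strains. In this range two incompatible wells are rigid \cite{DKMS00}, so three is the least possible number.

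(ii) The dimension is also the least possible, by the planar result quoted above. For $n>3$, the maps $(x,x')\mapsto(u(x),x')$ give nowhere $C^1$ solutions for three pairwise incompatible $SO(n)$-wells.

(iii) Conditions (A) and (B) are only claimed to be sufficient. We do not determine all $F$ for which \eqref{DP} is solvable, and we do not treat wells of unequal determinants.
\end{remark}

\begin{proof}[Proof of Corollary \ref{sym}]
If two wells are compatible, a simple laminate is a non-affine solution. Otherwise, draw an arrow $i\to j$ when $\det(C_i-C_j)>0$. Each pair of wells then carries exactly one arrow. The group permutes the wells transitively and preserves arrows, so every well has an outgoing arrow. Hence there is a directed cycle. A shortest one has length three, since a chord of a longer cycle would shorten it. These three wells satisfy (A), and Theorem \ref{main} applies.
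\end{proof}

Our starting point is the scheme of Liao and Yan \cite{LY26} for equations in divergence form. It rests on Condition $O_N$ of \cite{GKY26} and goes back to \cite{MS03}. There one uses a \emph{family} of $T_N$-configurations with endpoints in the constraint set, indexed by a moving base point. The arms of these configurations fill open sets, and shortening the arms gives new $T_N$-configurations. One then pushes the gradient along the arms in stages. In the same spirit, we construct relatively open sets $\U_\nu\subset SL(3)$ and piecewise affine maps $u_\nu$ with
\begin{equation}\label{scheme}
\begin{cases}
Du_\nu\in\U_\nu\ \text{ a.e. in }\Omega,\qquad u_\nu(x)=Fx\ \text{ on }\partial\Omega,\\
\sup_{G\in\U_\nu}\dist(G,K)\to0,\\
(Du_\nu)\text{ converges in }L^2(\Omega).
\end{cases}
\end{equation}

The direct analogue of Condition $O_N$ cannot hold for wells. The matrices compatible with a given well form a hypersurface, so the arms never fill an open set. Two observations replace it. First, the symmetric matrices $X$ with $\det(X-C_i)=0$ for $i=1,2,3$ index a three-parameter family of $T_3$-configurations, whose arms fill open pieces of these hypersurfaces (Lemma \ref{family} and Theorem \ref{arms}). Second, the hypersurfaces are saddle-shaped along rank-one lines, which supplies the missing direction (Lemma \ref{saddle}). The use of such second-order effects of frame indifference to find interior points comes from \cite{DK03}. The volume-preserving building blocks are those of \cite{MS99}.

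\section{Convex Integration, $T_3$-configurations and Condition $O_3^*$}

\subsection{Notation}
Let $\Sym$ be the space of real symmetric $3\times3$ matrices, with $\langle A,B\rangle=\tr(AB)$, and let
\[
\PP=\{C\in\Sym: C>0,\ \det C=1\}.
\]
Open sets and interiors in $\PP$ or $SL(3)$ are understood in the relative topology. On positive definite matrices, $\log\det$ is strictly increasing and strictly concave. This gives two facts that we use repeatedly:
\begin{itemize}
\item the difference of two distinct elements of $\PP$ is indefinite, and so has rank at least two;
\item three distinct elements of $\PP$ are never collinear.
\end{itemize}
We also use the expansion
\begin{equation}\label{det}
\det(A+B)=\det A+\langle\cof A,B\rangle+\langle A,\cof B\rangle+\det B,\qquad A,B\in\Sym .
\end{equation}

For a compact set $M\subset SL(3)$, the rank-one convex hull $M^{rc}$ consists of all $F$ such that $f(F)\le\max_Mf$ for every rank-one convex $f\colon\R^{3\times3}\to\R$. It is a compact subset of $SL(3)$, since $\pm\det$ and the norm are rank-one convex. For $L\subset\PP$ put
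\[
W(L)=\{F\in SL(3):F^TF\in L\}.
\]
Thus $K=W(\{C_1,\dots,C_N\})$.

A \emph{test function} is a function on $\PP$ of the form $\phi(C)=\max_{W(\{C\})}f$, with $f$ rank-one convex. If $F_0,F_1\in SL(3)$ differ by a matrix of rank at most one, then $F_t=(1-t)F_0+tF_1\in SL(3)$, and
\begin{equation}\label{rc}
\phi(F_t^TF_t)\le(1-t)\phi(F_0^TF_0)+t\phi(F_1^TF_1),\qquad0\le t\le1 .
\end{equation}
For compact $L\subset\PP$, define the \emph{hull}
\[
\widehat L=\{C\in\PP:\phi(C)\le\max\nolimits_L\phi\ \text{ for all test functions }\phi\}.
\]
Since $W(L)^{rc}$ is invariant under left multiplication by rotations, $W(L)^{rc}=W(\widehat L)$. If $M\subset\widehat L$ is compact, then $\widehat M\subset\widehat L$.

A \emph{congruence} is a map $C\mapsto T^TCT$ with $T\in SL(3)$. Permutations of the coordinates are congruences, because $T$ and $-T$ act in the same way. Right multiplication by $T$ preserves rank-one lines, so congruences preserve test functions and commute with taking hulls. The lenses, centres and configurations defined below are also preserved by congruences.

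A Lipschitz map is \emph{piecewise affine} on an open set $G$ if it is affine on each of countably many disjoint open subsets that cover almost all of $G$.

\subsection{Convex Integration Lemmas}

The following is the theorem of M\"uller and \v Sver\'ak on open relations with a constraint on a minor \cite{MS99}, in the case of the constraint $\det=1$ and affine data.

\begin{lemma}\label{MS}
Let $\U\subset SL(3)$ be bounded and open, let $M\subset\U$ be compact, and let $F\in M^{rc}$. On every ball $B\subset\R^3$ there is a piecewise affine Lipschitz map $w$ with $w(x)=Fx$ on $\partial B$ and $Dw\in\U$ a.e. in $B$.
\end{lemma}

For wells, the role of a rank-one segment is played by a two-dimensional set. For $A,B\in\PP$ let
\[
\rho(A,B)=\big(\tr(A^{-1}B)-3\big)^{1/2}.
\]
The \emph{lens} $\Lambda(A,B)$ is the set of $Y\in\PP$ such that
\begin{equation}\label{lens}
Ak=Yk=Bk\ \text{ for some }k\ne0,\qquad\rho(A,Y)+\rho(Y,B)<\rho(A,B).
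\end{equation}
In this situation $A,Y,B$ are distinct, and $k$ spans the kernel of each of their differences.

Let $k_1,k_2,k_3$ be a basis of $\R^3$ with dual basis $l_1,l_2,l_3$. If $A,B\in\PP$ and $Ak_1=Bk_1$, then
\[
B-A=a\,\sq{l_2}+b\,\sq{l_3}+w\,(l_2\otimes l_3+l_3\otimes l_2)
\]
for some $a,b,w\in\R$. Its cofactor matrix is $(ab-w^2)\sq n$, where $n=l_2\times l_3$ is parallel to $k_1$. Applying \eqref{det} to $A+(B-A)$ gives
\begin{equation}\label{rho}
\rho(A,B)^2=c\,(w^2-ab),\qquad c=n\cdot An>0 .
\end{equation}
The constant $c$ depends only on the basis and on the vector $Ak_1$. In particular, $\rho$ is symmetric on such pairs, and $\Lambda(A,B)=\Lambda(B,A)$.

Part (a) of the next lemma is a form of the planar two-well computation in \cite{BJ92}.

\begin{lemma}\label{lenslem}
Let $A,B,Y\in\PP$.
\begin{itemize}
\item[(a)] If $Y\in\Lambda(A,B)$, there is $t\in(0,1)$ such that $\phi(Y)\le(1-t)\phi(A)+t\phi(B)$ for all test functions $\phi$.
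\item[(b)] Suppose that $A,Y,B$ agree outside two diagonal positions, and that in one of these positions the entry of $Y$ lies strictly between those of $A$ and $B$. Then $Y\in\Lambda(A,B)$.
\item[(c)] If $A\ne B$ and $\det(A-B)=0$, then $B$ lies in the closure of $\Lambda(A,B)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) After a congruence, $A=I$ and $k=e_3$. We may then work with the upper left $2\times2$ blocks. Let $H=B^{1/2}$, which is not conformal. Every $2\times2$ matrix can be written uniquely as $F=p+qH$ with conformal matrices $p,q$. We regard $p,q$ as complex numbers, with moduli $|p|,|q|$. The quantity $|F|^2-2\det F$ is twice the squared norm of the anticonformal part of $F$. Applying this to $F$ and to $FH^{-1}=pH^{-1}+q$, we obtain, when $\det F=1$,
\[
\rho(I,F^TF)=|q|\,\rho(I,B),\qquad\rho(B,F^TF)=|p|\,\rho(I,B).
\]

Since $\tr Y^{1/2}\ge2$, there is $F\in SO(2)Y^{1/2}$ with $\tr F=2$, that is, with $\det(F-I)=0$. By \eqref{lens}, its coefficients satisfy $q\ne0$ and $|p|+|q|<1$. On the rank-one line
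\[
F_s=I+s(F-I)=p_s+sqH\in SL(2),
\]
choose $s>1$ with $|p_s|+s|q|=1$. Put $\theta=s|q|$. Then $F_s=(1-\theta)R+\theta R'H$ with $R,R'\in SO(2)$, and
\[
1=\det F_s=1-\theta(1-\theta)\det(R-R'H).
\]
So either $\theta=1$, or $R-R'H$ has rank one. In both cases $\phi(F_s^TF_s)\le(1-\theta)\phi(A)+\theta\phi(B)$. Since $F=(1-\frac1s)I+\frac1sF_s$, inequality \eqref{rc} gives the claim with $t=|q|$.

(b) Up to permuting coordinates and exchanging $A$ and $B$, we have $Y-A=\diag(0,\xi,-\zeta)$ and $B-Y=\diag(0,\xi',-\zeta')$ with $\xi,\xi'>0$. Indefiniteness gives $\zeta,\zeta'>0$. As the three points are not collinear, the Cauchy--Schwarz inequality
\[
\sqrt{\xi\zeta}+\sqrt{\xi'\zeta'}\le\sqrt{(\xi+\xi')(\zeta+\zeta')}
\]
is strict. Now use \eqref{rho}.

(c) After a congruence, $A=I$ and $B=\diag(1,b,1/b)$ with $b>1$. By (b), $\diag(1,s,1/s)\in\Lambda(A,B)$ for $1<s<b$.
\end{proof}

\begin{lemma}\label{saddle}
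Let $L\subset\PP$ be compact, and let $C,Y\in\PP$ be distinct with $\det(Y-C)=0$. Suppose that $\widehat L$ contains every $Y'\in\PP$ near $Y$ with $\det(Y'-C)=0$. Then $Y\in\inter\widehat L$.
\end{lemma}

\begin{proof}
After a congruence, $Y=I$ and $C=\diag(1,c_2,c_3)$, with $c_2<1<c_3$ and $c_2c_3=1$. Put $h(F)=\det(F^TF-C)$. A direct computation gives
\[
h(I+t\,e_j\otimes e_1)=(1-c_j)t^2,\qquad j=2,3.
\]
Fix a small $t_0>0$. For $F\in SL(3)$ close enough to $I$, consider the rank-one lines $F_j(t)=F(I+t\,e_j\otimes e_1)$ in $SL(3)$. They satisfy
\[
h(F_2(\pm t_0))>0>h(F_3(\pm t_0)).
\]
If $h(F)=0$, then $F^TF\in\widehat L$ by assumption. Otherwise $h$ vanishes on one of the two lines at parameters $-t_0<t_-<0<t_+<t_0$. The corresponding matrices belong to $W(\widehat L)$, and \eqref{rc} shows that $F^TF\in\widehat L$.
\end{proof}

\subsection{$T_3$-Configurations and Condition $O_3^*$}

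In this subsection, $C_1,C_2,C_3\in\PP$ and $L=\{C_1,C_2,C_3\}$.

\begin{definition}
A matrix $X\in\Sym$ is a \emph{centre} of $(C_1,C_2,C_3)$ if
\begin{itemize}
\item[(i)] each $X-C_i$ has rank two, with kernel $\R k_i$, and $k_1,k_2,k_3$ is a basis of $\R^3$;
\item[(ii)] $X$ is positive definite on each of the planes spanned by two of the $k_i$.
\end{itemize}
With $l_1,l_2,l_3$ the dual basis, the \emph{vertices} of $X$ are
\begin{equation}\label{vertex}
P_j=X+\tau_j\,\sq{l_j},\qquad\tau_j=\frac{1-\det X}{g_j},\qquad g_j=l_j\cdot(\cof X)l_j .
\end{equation}
\end{definition}

Here $g_j>0$ by (ii), and $\det P_j=1$ by \eqref{det}. Since $P_j$ is positive definite on the plane $l_j^\perp$, it belongs to $\PP$. Moreover,
\begin{equation}\label{common}
P_jk_i=Xk_i=C_ik_i\qquad\text{for }j\ne i.
\end{equation}
The centre itself need not belong to $\PP$.

\begin{definition}
The triple $(C_1,C_2,C_3)$ satisfies \emph{Condition $O_3^*$} if it has a centre whose vertices satisfy, for some $\sigma\in\{1,-1\}$,
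\begin{equation}\label{T3}
P_{i-\sigma}\in\Lambda_i:=\Lambda(P_{i+\sigma},C_i),\qquad i=1,2,3.
\end{equation}
We then say that the $C_i$ and $P_i$ form a \emph{$T_3$-configuration} with \emph{arms} $\Lambda_1,\Lambda_2,\Lambda_3$.
\end{definition}

The condition involves only one configuration. The next lemma shows that this configuration always belongs to a family with the same endpoints.

\begin{lemma}\label{family}
Let $X$ be a centre, normalized by a congruence so that $k_i=e_i$. The solutions $X'\in\Sym$ near $X$ of the equations $\det(X'-C_i)=0$, $i=1,2,3$, are centres. They form a smooth family
\[
X(Z)=X+Z+\diag q(Z),\qquad q(Z)=O(|Z|^2),
\]
indexed by the small matrices $Z\in\Sym$ with zero diagonal. If the kernel vector $k_i(Z)$ is normalized by $k_i(Z)\cdot e_i=1$, then $Z\mapsto k_i(Z)$ is a submersion at $0$ into the plane $\{k:k\cdot e_i=1\}$.
\end{lemma}

\begin{proof}
Let $B_i(Z,q)$ be obtained from $X+Z+\diag q-C_i$ by deleting the $i$th row and column. This matrix is invertible for small $(Z,q)$. Let $z_i\in\R^2$ be the $i$th column of $Z$ with its $i$th entry deleted. Since the $i$th row and column of $X-C_i$ vanish, the three equations are equivalent to
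\begin{equation}\label{q}
q_i=z_i\cdot B_i(Z,q)^{-1}z_i,\qquad i=1,2,3.
\end{equation}
The implicit function theorem gives $q(Z)$. The two entries of $k_i(Z)$ other than the $i$th form the vector $-B_i(Z,q(Z))^{-1}z_i$. Its derivative at $0$ is the surjective map $Z\mapsto-B_i(0,0)^{-1}z_i$. Properties (i) and (ii) persist by continuity.
\end{proof}

\begin{theorem}\label{arms}
Under Condition $O_3^*$, the arms, and in particular the vertices, are contained in $\inter\widehat L$.
\end{theorem}

\begin{proof}
1. Let $\phi$ be a test function, and choose $i$ so that $\phi(P_{i-\sigma})$ is the largest of its values at the vertices. By \eqref{T3} and Lemma \ref{lenslem}(a),
\[
\phi(P_{i-\sigma})\le(1-t)\phi(P_{i-\sigma})+t\phi(C_i)
\]
for some $t\in(0,1)$. Hence $\max_j\phi(P_j)\le\max_L\phi$. Thus the vertices lie in $\widehat L$, and by Lemma \ref{lenslem}(a) so do the arms.

2. Normalize the centre as in Lemma \ref{family}. The vertices $P_j(Z)$ of $X(Z)$ depend continuously on $Z$ and satisfy \eqref{common} with $k_i(Z)$. The inequality in \eqref{lens} is strict, so \eqref{T3} remains true for small $Z$. By Step 1,
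\begin{equation}\label{moved}
\Lambda(P_{i+\sigma}(Z),C_i)\subset\widehat L\qquad\text{for all small }Z.
\end{equation}

3. Let $Y\in\Lambda_i$. Then the kernel of $Y-C_i$ is $\R e_i$. If $Y'\in\PP$ is near $Y$ and $\det(Y'-C_i)=0$, then the kernel of $Y'-C_i$ is spanned by a vector $k'$ near $e_i$ with $k'\cdot e_i=1$. By Lemma \ref{family}, we can write $k'=k_i(Z)$, where $Z\to0$ as $Y'\to Y$. Hence
\[
Y'k'=C_ik'=P_{i+\sigma}(Z)k'.
\]
The strict inequality that expresses $Y\in\Lambda_i$ persists, and so $Y'\in\Lambda(P_{i+\sigma}(Z),C_i)$. By \eqref{moved}, $Y'\in\widehat L$. Lemma \ref{saddle} now gives $Y\in\inter\widehat L$.
\end{proof}

\subsection{Verification of Condition $O_3^*$}

The matrices $C_i$ need not commute, but their differences can be diagonalized by a common congruence.

\begin{lemma}\label{diagonal}
Let $C_1,C_2,C_3\in\Sym$ satisfy \textup{(A)}, or let them be distinct elements of $\PP$ satisfying \textup{(B)}. Then some congruence makes all the matrices $D_i=C_i-C_{i+1}$ diagonal.
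\end{lemma}

\begin{proof}
Let $\Pi$ be the span of the $D_i$, and note that $D_1+D_2+D_3=0$. We first show that $\Pi$ is a plane and that $\det$ vanishes on three distinct lines through its origin.

In case (A), the $D_i$ cannot be multiples of one matrix, since the three factors would have the same sign and sum zero. The determinant alternates in sign at the successive directions $D_1$, $D_1+D_2$, $D_2$, $-D_1$, which gives the three lines. In case (B), the $C_i$ are not collinear, and the lines are $\R D_i$.

Choose a basis $A,B$ of $\Pi$ with $A$ invertible. Then $A^{-1}B$ has three distinct real eigenvalues $s_j$. Let $k_j$ be corresponding eigenvectors, scaled so that $T=(k_1|k_2|k_3)\in SL(3)$. By symmetry,
\[
s_j\,k_i\cdot Ak_j=k_i\cdot Bk_j=s_i\,k_i\cdot Ak_j .
\]
Thus $T^TAT$ and $T^TBT$ are diagonal.
\end{proof}

\begin{theorem}\label{verify}
Let $C_1,C_2,C_3\in\PP$.
\begin{itemize}
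\item[(a)] If \textup{(A)} holds, then after a relabelling and a congruence there are $X_0\in\Sym$ and $\lambda_i,\mu_i>0$ with
\begin{equation}\label{normal}
C_i=X_0-\lambda_i\,\sq{e_{i+1}}+\mu_i\,\sq{e_{i+2}},\qquad i=1,2,3.
\end{equation}
\item[(b)] Every triple of the form \eqref{normal} satisfies Condition $O_3^*$. If $\det X_0\ne1$, the centre can be taken to be $X_0$, with $k_i=e_i$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: the normal form.} Exchanging two labels if necessary, assume $\delta_i>0$. By Lemma \ref{diagonal}, we may take the $D_i$ diagonal. Each is indefinite with positive determinant, so it has one positive and two negative entries. Since $\sum D_i=0$, the three positive entries occupy different positions. Permute the coordinates so that the positive entry of $D_i$ is in position $i+2$. Then
\[
(C_{i-1})_{ii}<(C_i)_{ii}<(C_{i+1})_{ii}.
\]
Let $X_0$ have the common off-diagonal entries of the $C_i$, and let $(X_0)_{ii}=(C_i)_{ii}$. This gives \eqref{normal}.

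\medskip
\emph{Step 2: centres with determinant different from one.} Assume \eqref{normal}. On the plane spanned by $e_i,e_{i+1}$ we have $X_0\ge C_i>0$, so $X_0$ is a centre with $k_i=e_i$. Let $X=X(Z)$ be the family through $X_0$ given by Lemma \ref{family}, and put $\eta=1-\det X$. We claim that, for all sufficiently small $Z$ with $\eta\neq0$, the inclusions \eqref{T3} hold with $\sigma=\operatorname{sign}\eta$.

By cyclic symmetry it suffices to treat $i=1$. Write
\[
C_1-X=-\lambda\,\sq{l_2}+\mu\,\sq{l_3}+w\,(l_2\otimes l_3+l_3\otimes l_2).
\]
The coefficients are continuous in $Z$, and $(\lambda,\mu,w)=(\lambda_1,\mu_1,0)$ at $Z=0$. At $Z=0$, the matrices
\[
C_1-P_2=\diag(0,-\lambda-\tau_2,\mu),\qquad C_1-P_3=\diag(0,-\lambda,\mu-\tau_3)
\]
are nonzero and hence indefinite. Also, the equation $\det C_1=1$ reads
\[
\mu g_3-\lambda g_2-\eta=(X_0)_{11}\lambda\mu>0\qquad\text{at }Z=0.
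\]
Consequently, for all small $Z$,
\begin{equation}\label{ineq}
\lambda,\mu>0,\qquad\tau_2>-\lambda,\qquad\tau_3<\mu,\qquad(\mu g_3-\lambda g_2-\eta)^2>4g_2g_3w^2 .
\end{equation}

By \eqref{rho}, the numbers $\rho(P_2,C_1)$, $\rho(P_3,C_1)$, $\rho(P_2,P_3)$ are a common positive multiple of $r_2,r_3,r\ge0$, where
\[
r_2^2=\mu(\lambda+\tau_2)+w^2,\qquad r_3^2=\lambda(\mu-\tau_3)+w^2,\qquad r^2=\tau_2\tau_3 .
\]
Using $\tau_j=\eta/g_j$ and \eqref{ineq}, we find for $\eta\ne0$ that
\begin{align*}
\big((r_2+r_3)^2-r^2\big)\big((r_2-r_3)^2-r^2\big)
&=(r_2^2-r_3^2-r^2)^2-4r^2r_3^2\\
&=(\mu\tau_2-\lambda\tau_3-\tau_2\tau_3)^2-4\tau_2\tau_3w^2\\
&=\frac{\eta^2}{g_2^2g_3^2}\Big[(\mu g_3-\lambda g_2-\eta)^2-4g_2g_3w^2\Big]>0 .
\end{align*}
The first factor on the left is positive. Indeed, $r^2<\mu\tau_2<r_2^2$ if $\eta>0$, and $r^2<\lambda|\tau_3|<r_3^2$ if $\eta<0$. Hence $|r_2-r_3|>r$. Finally, $r_2^2-r_3^2=\mu\tau_2+\lambda\tau_3$ has the sign of $\eta$. Together with \eqref{common}, this gives $P_3\in\Lambda(P_2,C_1)$ if $\eta>0$, and $P_2\in\Lambda(P_3,C_1)$ if $\eta<0$, as claimed.

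\medskip
\emph{Step 3: the case $\det X_0=1$.} It remains to find arbitrarily small $Z$ with $\det X(Z)\ne1$. Suppose instead that $\det X(Z)=1$ for all small $Z$.

Then $X_0$ coincides with its vertices, so $X_0\in\PP$. The first-order terms give $\langle X_0^{-1},Z\rangle=0$ for every $Z$ with zero diagonal. Thus $X_0$ is diagonal. A diagonal congruence preserves both the form \eqref{normal} and our supposition, so we may assume $X_0=I$. Now $(1-\lambda_i)(1+\mu_i)=1$, that is, $1/\mu_i=1/\lambda_i-1$.

Take $Z=s(e_1\otimes e_2+e_2\otimes e_1)$. By \eqref{q},
\[
q_1=\frac{s^2}{\lambda_1}+O(s^3),\qquad q_2=-\frac{s^2}{\mu_2}+O(s^3),\qquad q_3=0 .
\]
Therefore
\[
\det X(Z)=1+\Big(\frac1{\lambda_1}-\frac1{\lambda_2}\Big)s^2+O(s^3).
\]
It follows that $\lambda_1=\lambda_2$, and likewise $\lambda_2=\lambda_3$. Hence $\sum C_i=\sum C_i^{-1}=\kappa I$ for some $\kappa>0$.

For every small $Z$, formula \eqref{det} and $\det X(Z)=1$ now yield
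\[
0=\sum_{i=1}^3\det(X(Z)-C_i)=\kappa\big(\tr X(Z)-\tr\cof X(Z)\big)=\kappa\det(X(Z)-I).
\]
This is impossible, because $\det(X(Z)-I)=2Z_{12}Z_{23}Z_{13}+O(|Z|^4)$.
\end{proof}

For case (B) and for Theorem \ref{cubic}, we also need the region enclosed by the vertices. Let $X\in\Sym$ be positive definite on the three coordinate planes, with $\eta=1-\det X\ne0$. Let $V(X)=\{P_1,P_2,P_3\}\subset\PP$ be given by \eqref{vertex} with $l_j=e_j$, and put
\[
\Delta(X)=\{X+\diag(y_1,y_2,y_3)\in\PP:\ \eta y_j>0\text{ for }j=1,2,3\}.
\]

\begin{lemma}\label{triangle}
We have $\Delta(X)\subset\inter\widehat{V(X)}$.
\end{lemma}

\begin{proof}
Let $Y=X+\diag(y_1,y_2,y_3)\in\Delta(X)$. Since $Y-P_1$ is indefinite, $y_1$ lies strictly between $0$ and $\tau_1$. The matrix $X'=X+y_1\sq{e_1}$ is a convex combination of $X$ and $P_1$, so it is positive definite on the coordinate planes. Hence there are $a,b\in\R$ with
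\[
A=X'+a\,\sq{e_3}\in\PP,\qquad B=X'+b\,\sq{e_2}\in\PP .
\]
Since $Y-B=\diag(0,y_2-b,y_3)$ is indefinite, $y_2$ lies strictly between $0$ and $b$. Lemma \ref{lenslem}(b) gives
\[
A\in\Lambda(P_3,P_1),\qquad B\in\Lambda(P_2,P_1),\qquad Y\in\Lambda(A,B).
\]
Thus $\Delta(X)\subset\widehat{V(X)}$.

To see that $Y$ is an interior point, take a small $s>0$ and set
\[
X''=Y-s\,\sq{e_3},\qquad C_i''=X''-s\,\sq{e_{i+1}}+\mu_i\,\sq{e_{i+2}},
\]
with $\mu_i$ chosen so that $\det C_i''=1$. Then $\mu_i>0$ and $\mu_i=O(s)$, so $C_i''\in\Delta(X)$. This triple has the form \eqref{normal}, with $\det X''<1$, and $Y$ is a vertex of $X''$. By Theorems \ref{verify}(b) and \ref{arms}, $Y$ is interior to the hull of $\{C_1'',C_2'',C_3''\}$. That hull is contained in $\widehat{V(X)}$.
\end{proof}

\section{Proofs of the Main Theorems}

\subsection{Main stage theorem}

\begin{theorem}\label{stage}
Let $M\subset\PP$ be compact, and let $\U\subset SL(3)$ be an open set containing $W(M)$, all of whose elements have norm at most $R_0$. Let $v\colon\R^3\to\R^3$ be Lipschitz, and piecewise affine on a bounded open set $G$, with $Dv\in W(\widehat M)$ a.e. in $G$.

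For every $r>0$, there are a Lipschitz map $\tilde v\colon\R^3\to\R^3$ and a countable family $\B$ of disjoint open balls in $G$ such that:
\begin{itemize}
\item[(a)] the balls have radii less than $r$ and cover almost all of $G$, and $v$ is affine on each of them;
\item[(b)] $\tilde v=v$ outside the union of the balls, and $\|\tilde v-v\|_{L^\infty}\le2R_0r$;
\item[(c)] $\tilde v$ is piecewise affine on $G$, and $D\tilde v\in\U$ a.e. in $G$.
\end{itemize}
\end{theorem}

\begin{proof}
Vitali's covering theorem, applied in each affine piece of $v$, gives (a). On each ball $B\in\B$, the constant matrix $Dv$ belongs to $W(M)^{rc}$, and so has norm at most $R_0$. Lemma \ref{MS} gives a piecewise affine map $\varphi_B$, vanishing on $\partial B$, with $Dv+D\varphi_B\in\U$ a.e. in $B$. Extend $\varphi_B$ by zero. All finite sums of these maps are $2R_0$-Lipschitz and bounded by $2R_0r$. Hence $\tilde v=v+\sum_B\varphi_B$ satisfies (b) and (c).
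\end{proof}

\subsection{Constructions of $\U_\nu$ and $u_\nu$}

Let $L\subset\PP$ be finite. A \emph{chain} for $L$ is a sequence of nonempty compact sets $L_1,L_2,\ldots\subset\PP$ such that
\begin{equation}\label{chain}
L_\nu\subset\inter\widehat{L_{\nu+1}}\ \text{ for all }\nu,\qquad\max_{C\in L_\nu}\dist(C,L)\to0,\qquad L_\nu\cap L=\emptyset\ \text{ for large }\nu .
\end{equation}
This is a version of the in-approximations used in \cite{MS99}. Let $\A(L)$ be the union of the sets $\inter\widehat{L_1}$ over all chains for $L$. Since a tail of a chain is a chain, every member of a chain is contained in $\A(L)$.

\begin{lemma}\label{Aprop}
The set $\A(L)$ is open, increases with $L$, and is invariant under every congruence that preserves $L$. If $M\subset\A(L)$ is compact, then $\widehat M\subset\A(L)$.
\end{lemma}

\begin{proof}
The first three properties follow from the definition. The termwise union of finitely many chains is a chain. Hence, by compactness, $M\subset\inter\widehat{L_1}$ for a single chain. For $T\in SL(3)$ near $I$ we have $T^TMT\subset\widehat{L_1}$, and so $T^T\widehat MT\subset\widehat{L_1}$. This shows that $\widehat M\subset\inter\widehat{L_1}$.
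\end{proof}

\begin{theorem}\label{solve}
Let $L\subset\PP$ be finite, let $K=W(L)$, and let $F\in W(\A(L))$. For every bounded domain $\Omega$ and every $\epsilon>0$, problem \eqref{DP} has a Lipschitz solution with $\sup_\Omega|u(x)-Fx|<\epsilon$ that uses at least two wells, on sets of positive measure, in every ball contained in $\Omega$. In particular, $u$ is nowhere $C^1$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Choose a chain with $F^TF\in\widehat{L_1}$. For $\nu\ge1$, choose an open set $O_\nu$ with $L_\nu\subset O_\nu\subset\widehat{L_{\nu+1}}$, contained in the $1/\nu$-neighbourhood of $L_\nu$ and disjoint from $L$ for large $\nu$. Put $\U_\nu=W(O_\nu)$. These sets lie in a fixed ball of radius $R_0$ about the origin. They are disjoint from $K$ for large $\nu$ and satisfy the second line of \eqref{scheme}.

Choose $r_\nu>0$ with $2R_0\sum_{\nu\ge0}r_\nu<\epsilon$. Let $u_0(x)=Fx$ and $G_0=\Omega$. Given $u_\nu$ and $G_\nu$, apply Theorem \ref{stage} with
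\[
v=u_\nu,\qquad G=G_\nu,\qquad M=L_{\nu+1},\qquad\U=\U_{\nu+1},\qquad r=r_\nu .
\]
Call the resulting map $u_{\nu+1}$ and the family of balls $\B_\nu$, and let $G_{\nu+1}$ be their union. The induction continues because $\U_{\nu+1}\subset W(\widehat{L_{\nu+2}})$. The open sets $G_\nu$ decrease and have full measure in $\Omega$.

\medskip
\emph{Step 2.} The maps $u_\nu$ are $R_0$-Lipschitz on $\R^3$. They converge uniformly to a Lipschitz map $u$ that equals $Fx$ outside $\Omega$ and satisfies $\sup|u(x)-Fx|<\epsilon$.

If $\nu'>\nu$ and $B\in\B_\nu$, then $u_{\nu'}=u_\nu$ on $\partial B$. Hence
\begin{equation}\label{mean}
\int_B(Du_{\nu'}-Du_\nu)\,dx=0 .
\end{equation}
Since $Du_\nu$ is constant on each such ball, it follows that
\[
\|Du_{\nu'}-Du_\nu\|_{L^2(\Omega)}^2=\|Du_{\nu'}\|_{L^2(\Omega)}^2-\|Du_\nu\|_{L^2(\Omega)}^2 .
\]
The norms $\|Du_\nu\|_{L^2(\Omega)}$ are therefore nondecreasing, and they are bounded. Thus $Du_\nu\to Du$ in $L^2(\Omega)$. This establishes \eqref{scheme} and shows that $Du\in K$ a.e.

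\medskip
\emph{Step 3.} Suppose that $Du$ lies a.e. in one well on a ball $B'\subset\Omega$. A Lipschitz map on a ball whose gradient lies a.e. in $SO(3)$ is affine \cite{Re67}. After a linear change of variables, this shows that $Du$ equals a constant $F'\in K$ on $B'$.

For all large $\nu$, the ball $B'$ contains some $B\in\B_\nu$. Letting $\nu'\to\infty$ in \eqref{mean} gives $F'=Du_\nu|_B\in\U_\nu$. This contradicts $\U_\nu\cap K=\emptyset$. So at least two wells are used in every ball. The essential oscillation of $Du$ at each point is thus at least the minimal distance between two wells.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $L=\{C_1,C_2,C_3\}$ and $\mathcal O=W(\A(L))$. By Theorem \ref{solve}, it suffices to construct a chain $L_\nu=\{C_1^\nu,C_2^\nu,C_3^\nu\}$ with $C_i^\nu\to C_i$. We may first apply any congruence.

\medskip
\emph{Case} (A). By Theorem \ref{verify}, Condition $O_3^*$ holds. Fix a corresponding centre $X$, with vertices $P_j$ and arms $\Lambda_i$. By Lemma \ref{lenslem}(c), there are points $C_i'\in\Lambda_i$ arbitrarily close to $C_i$. They satisfy $C_i'\ne C_i$ and $C_i'k_i=Xk_i$.

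Let $M\subset\Lambda_1\cup\Lambda_2\cup\Lambda_3$ be finite. If each $C_i'$ is close enough to $C_i$, then $X$ is a centre of $(C_1',C_2',C_3')$ with the same vertices. Since the inequality in \eqref{lens} is strict, this shortened triple still satisfies \eqref{T3}, and its arms still contain $M$. By Theorem \ref{arms}, $M$ lies in the interior of the hull of $\{C_1',C_2',C_3'\}$.

Start with any points $C_i^1\in\Lambda_i$. Applying the last observation with $M=L_\nu$, choose inductively $C_i^{\nu+1}\in\Lambda_i$ with $0<|C_i^{\nu+1}-C_i|<1/\nu$ and $L_\nu\subset\inter\widehat{L_{\nu+1}}$. This is the required chain.

\medskip
\emph{Case} (B). By Lemma \ref{diagonal}, we may take the $D_i$ diagonal. Each is singular and indefinite, so it has exactly one zero diagonal entry. These zeros occupy different positions, since otherwise every linear combination of the $D_i$ would be singular. Permute the coordinates so that $D_i$ vanishes in position $i+2$.

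Then there is $X_0\in\Sym$ such that each $C_i-X_0$ is a multiple of $\sq{e_i}$. This matrix is positive definite on the coordinate planes. Also $\eta=1-\det X_0\neq0$, because the $C_i$ are distinct. Thus $L=V(X_0)$.

For small $s\ge0$, put $X_s=X_0+s\eta I$. Then $X_s$ is positive definite on the coordinate planes, and $1-\det X_s$ has the sign of $\eta$. For $0\le s'<s$, formula \eqref{vertex} and Lemma \ref{triangle} give
\[
V(X_s)\subset\Delta(X_{s'})\subset\inter\widehat{V(X_{s'})}.
\]
In particular, $V(X_s)\subset\Delta(X_0)$ is disjoint from $L$. Hence $L_\nu=V(X_{s/\nu})$, for a fixed small $s>0$, is the required chain. \qed

\subsection{Proof of Theorem \ref{cubic}}

Let $C=U^2$ and $L=\{R^TCR:R\in\mathcal G\}$. It suffices to show that $I\in\A(L)$. Indeed, $\A(L)$ is open, and Theorem \ref{solve} gives infinitely many solutions as $\epsilon\to0$. Let $S$ be the rotation with $Se_j=e_{j+1}$, let $J_j$ be the half-turn about $e_j$ for $j=1,2,3$, and let $J_0=I$.

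\medskip
\emph{Step 1: $\A(L)$ is not empty.} Let $C'$ be one of the four matrices $J_mCJ_m$, $0\le m\le3$, and put $C_j=S^{-j}C'S^j\in L$. For this triple, $\delta_1=\delta_2=\delta_3$. Suppose that the span $\Pi$ of its differences contains an invertible matrix. Then the $C_j$ are distinct and satisfy (A) or (B). The preceding proof and Lemma \ref{Aprop} show that $\A(L)\ne\emptyset$.

Suppose instead that $\det$ vanishes on $\Pi$ for all four choices of $C'$. Let $\omega$ be a primitive cube root of unity, and set
\[
\alpha=\sum_{j=1}^3\omega^jC'_{jj},\qquad\beta=\sum_{j=1}^3\omega^jC'_{j+1,j+2}.
\]
The matrix $H=\sum_j\omega^jC_j$ lies in the complexification of $\Pi$. Its entries are $H_{jj}=\omega^{-j}\alpha$ and $H_{j+1,j+2}=\omega^{-j}\beta$. Therefore
\[
0=\det H=\alpha^3-3\alpha\beta^2+2\beta^3=(\alpha-\beta)^2(\alpha+2\beta).
\]

The four choices of $C'$ have the same $\alpha$, and their values of $\beta$ add up to zero. If $p$ of these values equal $\alpha$ and the others equal $-\alpha/2$, then $(3p-4)\alpha=0$. So $\alpha=0$, and all four values of $\beta$ vanish. It follows that the diagonal entries of $C$ are equal, and that in each $J_mCJ_m$ the off-diagonal entries are equal to one another. Hence $C=I$, a contradiction.

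\medskip
\emph{Step 2: $\A(L)$ contains a diagonal matrix.} Take $Y\in\A(L)$, and write $Y=F^TF$ with $F\in SL(3)$ upper triangular. The matrices $F$ and $J_3FJ_3$ differ only in the third column. By Lemma \ref{Aprop} and \eqref{rc}, both of them and their midpoint $F'$ belong to $W(\A(L))$. The only off-diagonal entry of $F'$ that can be nonzero is $F'_{12}$. For the same reason, the diagonal matrix $\frac12(F'+J_1F'J_1)$ belongs to $W(\A(L))$.

\medskip
\emph{Step 3: $I\in\A(L)$.} By openness, $\A(L)$ contains a diagonal matrix with distinct entries whose middle value $b$ is different from $1$. By invariance, it contains the set $M$ of its three cyclic permutations. After exchanging two coordinates if necessary, these matrices have the form \eqref{normal} with $X_0=bI$. The set $V(bI)$ is unchanged by this exchange, so Theorems \ref{verify}(b) and \ref{arms} give $V(bI)\subset\widehat M$.

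Finally, $I\in\Delta(bI)$, because $1-b$ and $1-b^3$ have the same sign. By Lemmas \ref{triangle} and \ref{Aprop}, $I\in\widehat M\subset\A(L)$. \qed

\subsection{Proof of Theorem \ref{linear}}

Let $T$ be given by Lemma \ref{diagonal} for the triple $E_1,E_2,E_3$, and replace $v(x)$ by $T^Tv(Tx)-T^TE_1Tx$. The strain $e=\frac12(Dv+Dv^T)$ is now diagonal and takes at most three values. Their differences are invertible, so each one of $e_{11},e_{22},e_{33}$ determines $e$.

We work in a cube with edges parallel to the axes. Since the off-diagonal strains vanish, the Saint-Venant identities give
\[
\partial_1\partial_2e_{33}=0,\qquad\partial_2^2e_{11}+\partial_1^2e_{22}=0
\]
in the sense of distributions. No derivative in $x_3$ occurs, so both equations hold on almost every slice $\{x_3=\text{const}\}$.

On such a slice, $e_{33}=f(x_1)+g(x_2)$ a.e., and $g$ takes at most three values outside a null set. Moreover, $e_{11}$ is a function of $e_{33}$. For a smooth compactly supported $\psi(x_1)$, the function
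\[
h(x_2)=\int e_{11}\,\psi\,dx_1
\]
therefore takes at most three values outside a null set. On the other hand, $h''=-\int e_{22}\psi''\,dx_1$ is bounded. So $h$ has a continuous representative, and it must be constant.

Since $\psi$ is arbitrary, $e_{11}$, and with it $e$, is independent of $x_2$. Permuting the coordinates shows that $e$ is constant on the cube. By connectedness it is constant on the whole domain, and a map with constant symmetric gradient is affine. \qed

\end{document}
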